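\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}

\title{Large deviations of the free energies of a Wigner matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
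\begin{abstract}
We determine how unlikely it is for mean-field models built on a Wigner
matrix to have atypical free energies. The spins take finitely many
values, and the energy is any continuous function of the empirical law
of the spins and their local fields. This covers non-convex vector spin
glasses with pair interactions and Ising perceptrons. We prove that these
free energies satisfy one joint large deviation principle at speed $n$,
in both tails. The rate function is the same for all sub-Gaussian
entries. Wherever it is finite, it equals the largest amount by which
some free energy exceeds its annealed value. The proof replaces an
arbitrary deviation by a planted matrix and bounds the cost of planting
by a quantity that does not involve the dimension.
\end{abstract}
\maketitle

\section{Introduction}

One random matrix carries many mean-field models. The
Sherrington--Kirkpatrick model, its vector and multi-species variants,
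and the Ising perceptron all compute an energy from the spins and their
local fields. Each free energy concentrates. The large deviation problem
asks for the exponential rate at which it takes an atypical value
\cite{Tal07,PR08}. We solve this problem for all such models at once.

Let $W=X/\sqrt n$ be a real symmetric $n\times n$ matrix. The entries
$X_{ij}$, $i\leq j$, are independent and centered, have variance one for
$i<j$, and satisfy $\E e^{cX_{ij}^2}\leq2$ for a fixed $c>0$. We write $G$
for the Gaussian orthogonal ensemble (GOE), whose density is proportional
to $e^{-n\tr G^2/4}$.

Fix a finite set $A$ of species and deterministic labelings $x=x^n\in A^n$
whose frequencies converge to a positive probability vector $\mu$. For a
finite set $B$, the \emph{type} of a configuration $w\in B^n$ is
\[
 \pi(W;x,w)=\frac1n\sum_{i=1}^n
 \delta_{\left(x_i,\;w_i,\;((W\ind_{x=a})_i)_{a\in A},\;
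 ((W\ind_{w=b})_i)_{b\in B}\right)} .
\]
We compare laws by the Wasserstein distance $d$ of order one, using the
discrete metric on labels and the $\ell^1$ metric on fields. A
\emph{potential} consists of a set $B=\{1,\ldots,k\}$ and a $d$-Lipschitz
function $U$ of such laws. Its free energy and annealed free energy are
\[
 \Psi_U(W,x)=\frac1n\log\sum_{w\in B^n}e^{nU(\pi(W;x,w))},\qquad
 \bar\Psi_U=\lim_{n\to\infty}\frac1n\log\E e^{n\Psi_U(G,x)} .
\]
The limit exists and is given by \eqref{eq:annealed}. We often omit $x$.

By Markov's inequality, $\Psi_U(G)$ exceeds $\bar\Psi_U+s$ with probability
at most $e^{-ns+o(n)}$. For one potential this bound is rarely sharp, and
it says nothing about lower deviations. It becomes sharp when it is
applied to all potentials together.

\subsection{Main results}
Let $\mathcal U$ be the set of potentials. The \emph{profile} of $W$ is
$\boldsymbol\Psi(W)=(\Psi_U(W))_{U\in\mathcal U}$, a point of
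$\R^{\mathcal U}$ with the product topology.

\begin{theorem}[Large deviation principle]\label{main:ldp}
The profile satisfies a large deviation principle at speed $n$. There is
a function $I$ with compact level sets such that, for every Borel set $E$,
\[
 -\inf_{E^\circ}I
 \leq\liminf_{n\to\infty}\frac1n\log\Prob\{\boldsymbol\Psi(W)\in E\}
 \leq\limsup_{n\to\infty}\frac1n\log\Prob\{\boldsymbol\Psi(W)\in E\}
 \leq-\inf_{\overline E}I .
\]
The function $I$ has a unique zero and does not depend on the laws of the
entries. Whenever $I(t)<\infty$,
\begin{equation}\label{eq:rate}
 I(t)=J(t):=\sup_{U\in\mathcal U}\,(t_U-\bar\Psi_U).
\end{equation}
\end{theorem}

Thus a lower deviation of one model, if it occurs at speed $n$, costs
exactly as much as the upper deviations that accompany it in other
models. Theorem~\ref{main:formulas} gives a formula for $I$ that is valid
at every point.

\begin{corollary}[Individual models]\label{main:single}
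Let $U$ be $d$-continuous. The free energy $\Psi_U(W)$ and the
ground-state energy $\max_wU(\pi(W;x,w))$ satisfy large deviation
principles at speed $n$, with good rate functions that do not depend on
the laws of the entries. If $U$ grows at most linearly in $d$, then
$n^{-1}\log\E e^{sn\Psi_U(W)}$ converges for every real $s$.
\end{corollary}

Energies linear in the fields give every spin glass with pair
interactions, finitely many spin values and an external field. With two
species, the off-diagonal block of $W$ is a rectangular matrix with
independent entries. This gives the bipartite model, the
$\ell^\infty\to\ell^1$ norm, and the Ising perceptron with any Lipschitz
loss. No convexity is assumed.

The rate can be infinite. Let $P_x^\perp$ project onto the vectors with
mean zero in each species.

\begin{corollary}[Centered models]\label{main:centered}
For every potential $U$ and every $\delta>0$,
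\[
 \frac1n\log\Prob\bigl\{\Psi_U(P_x^\perp GP_x^\perp)
 \leq\E\Psi_U(P_x^\perp GP_x^\perp)-\delta\bigr\}\longrightarrow-\infty .
\]
\end{corollary}

Our formulas are infinite-dimensional, and we do not evaluate them for
particular models. Interactions given by tensors of order three or more
are not treated.

\subsection{Related work}
\emph{Deviations of spin glass free energies.}
Talagrand~\cite{Tal07} asked for the exponential rate of every real moment
of the Sherrington--Kirkpatrick partition function and found it for
nonnegative exponents. Parisi and Rizzo~\cite{PR08} studied the deviations
by the replica method. Dembo and Zeitouni~\cite{DZ15} obtained both tails
for a quadratic form on the sphere with a random field. Upper tails of the
ground-state energy were found by Huang and Sellke~\cite{HS23} for mixed
spherical models and by Chen, Guionnet, Ko, Lacroix-A-Chez-Toine and
Mourrat~\cite{CGKLM} for Ising models. These results rest on a Parisi
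formula or on diagonalization. We know of no earlier two-sided principle
for non-convex models or for general nonlinear energies of the fields.

\emph{Non-convex models.}
Convergence of the typical free energy is itself recent. Chen, Issa and
Mourrat~\cite{CIM} identified the limit for centered multi-species Ising
models. Ho~\cite{Ho} proved convergence for general vector spin glasses,
and Chen, Ho and Issa~\cite{CHI} identified that limit. Their Hamiltonians
are linear in the disorder and may have any order. For pair interactions,
these theorems concern the zero of $I$. We do not use them.

\emph{Matrices and graphs.}
The largest eigenvalue has large deviations at speed $n$~\cite{BDG}, with
a rate that can depend on the entry law~\cite{AGH}. Joint principles for
all subgraph densities and for all local statistics of a random graph are
due to Chatterjee and Varadhan~\cite{CV} and to Bordenave and
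Caputo~\cite{BC}. Theorem~\ref{main:ldp} plays this role for optimization
over spin configurations. The sets of attainable types are the objects
compared in the action convergence of Backhausz and Szegedy~\cite{BS}.

\emph{Methods.}
Our functional $f$ is a Gaussian analogue of Bowen's
$f$-invariant~\cite{Bowen}; see \cite{BBS} for its connection with random
regular graphs. Counting extensions over a closed substructure goes back
to Shelah and Spencer~\cite{SS}. We use planting as in \cite{AC} and
Gaussian conditioning as in \cite{Bolthausen}. That many orthogonal
configurations resist perturbation is an idea of Subag~\cite{Subag}, also
used in \cite{HS23}. Lemma~\ref{loc:cycle} is a superconcentration
estimate in the sense of \cite{Chatterjee}, related to the dominance of
tree diagrams in \cite{MW,JP}. In \eqref{loc:stable}, a change of size
$\delta$ in an objective moves the response at its maximum by
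$O(\sqrt\delta)$. This is the principle behind the response calibration
of Xie~\cite{Xie}.

\subsection{Organization and notation}
Section~\ref{sec:formulas} states the variational formulas and
Section~\ref{sec:ideas} outlines the argument. The proofs are in
Appendices~\ref{app:planted}--\ref{app:main}.

On $\R^n$, the inner product and the norms $\|\cdot\|$ and $\|\cdot\|_1$
refer to the uniform probability measure on the sites, and
$u\otimes v=uv^{\mathsf T}/n$. For operators, $\|\cdot\|$ is the operator
norm and $\|\cdot\|_F$ is the unnormalized Frobenius norm. We write $P_z$
for the projection onto functions of $z$, and $P^\perp=1-P$. Shannon
entropy is $H$ and relative entropy is $\KL$. For a random vector $Z$, let
$D(Z\mid\cG)$ be the expected relative entropy of its conditional law with
respect to the standard Gaussian law.

We use Talagrand's inequality~\cite{Tal96}: a law at relative entropy $k$
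from a Gaussian law of covariance $\sigma^2\mathrm{Id}$ can be coupled
with it at mean squared distance at most $2\sigma^2k$. In particular, any
random symmetric $Y$ can be coupled with $G$ so that
\begin{equation}\label{eq:T2}
 \E\|Y-G\|_F^2\leq\tfrac4n\KL(Y\|G).
\end{equation}
We also use the standard bound $\Prob\{\|W\|>K\}\leq e^{-c'K^2n}$ for large
$K$, and general large deviation results from \cite{DZ}. Each $\Psi_U$ is
Lipschitz in the operator norm, uniformly in $n$. Changing $x$ at $\eps n$
sites changes it by $O((1+\|W\|)\sqrt\eps)$.

\section{The variational formulas}\label{sec:formulas}

A \emph{system} is a standard probability space $\Omega$ with a bounded
self-adjoint operator $T$ on $L^2(\Omega)$. A \emph{label} is a
finite-valued random variable $y$, and its \emph{fields} are the variables
$T\ind_{y=b}$. Each system has a species label $x$ of law $\mu$. The type
$\pi(x,w)$ is the joint law of $x$, $w$ and their fields.

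A $\sigma$-algebra $\cD\supseteq\sigma(x)$ is \emph{invariant} if $T$
commutes with $Q=\E[\,\cdot\mid\cD]$. A \emph{base} is either an invariant
$\sigma$-algebra with this $Q$, or the \emph{plain base} $\cD=\sigma(x)$
with $Q=0$. Over the plain base, labels are taken to refine $x$, and we
drop $\cD$ from the notation.

Let $L\subseteq Q^\perp L^2(y)$ have orthonormal basis
$u=(u_1,\ldots,u_r)$. Put $M_{jk}=\langle u_j,Tu_k\rangle$ and $g=Tu-Mu$.
Define
\begin{equation}\label{eq:F}
 \begin{split}
 F(y,L\mid\cD)&=H(y\mid\cD)-D(g\mid\cD,y)-\tfrac14\|M\|_F^2\\
 &=H(y\mid\cD)-D(Tu\mid\cD,y)+\tfrac14\|M\|_F^2 .
 \end{split}
\end{equation}
We write $F(y\mid\cD)$ when $L=Q^\perp L^2(y)$. This is the exponent of the
expected number of configurations that look like $y$.

A label is \emph{derived} from $y$ over $\cD$ if it results from finitely
many refinements, each measurable with respect to $\cD$, the current label
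and its fields. Set
\[
 f(y\mid\cD)=\inf\{F(y'\mid\cD):y'\text{ is derived from }y\text{ over }\cD\}.
\]
The label $y$ is \emph{$\eps$-stable} if
$-\infty<F(y\mid\cD)\leq f(y\mid\cD)+\eps$.

A \emph{planting} $q$ consists of a system and two labels $z,y$. It is
\emph{plain} if the base is plain; then $z=x$ and $P=0$. It is
\emph{centered} if $T$ vanishes on $L^2(z)$ and the base is $\sigma(z)$;
then $P=P_z$. We require that $F(q):=F(y\mid\sigma(z))$ be finite.

The \emph{planted system} $(\Omega_q,T_q)$ keeps $y$ and its fields and
makes all further fields Gaussian. Let $\cF_0$ be generated by $z$, $y$
and the fields of $y$, and put $T_q=T$ on $E_0=\ran P+L^2(y)$. Given
$\cF_m$ and $E_m$, choose an $\cF_m$-measurable label $y_{m+1}$ refining
the earlier labels, such that $P_{m+1}:=P_{y_{m+1}}$ satisfies
\begin{equation}\label{eq:mesh}
 \|P_{m+1}^\perp T_qv\|\leq2^{-m}\|v\|\qquad(v\in E_m).
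\end{equation}
Its cells are chosen to be continuity sets of positive measure in the
generating variables. Put $E_{m+1}=L^2(y_{m+1})$. For each vector $e$ of an
orthonormal basis of $E_{m+1}\ominus E_m$, adjoin an independent standard
Gaussian $g_e$ and set $T_qe=g_e+v_e$, where $v_e\in E_m$ is determined by
symmetry of $T_q$. These Gaussians and $\cF_m$ generate $\cF_{m+1}$. The
space $\Omega_q$ is generated by all the $y_m$. We fix one such
construction for each $q$.

Appendix~\ref{app:planted} constructs random matrices $W^q$, in every
dimension, that converge to this system. For a plain planting put
\[
 h(q)=\sup_{\cD}f(y\mid\cD),\qquad \kappa(q)=h(q)-F(q),
\]
where $\cD$ ranges over the invariant $\sigma$-algebras of $\Omega_q$.
Taking the whole $\sigma$-algebra shows that $h(q)\geq0$.

\begin{theorem}\label{main:formulas}
For every potential $U$,
\begin{align}
 \bar\Psi_U&=\sup\{U(\pi(x,w))+F((x,w))\},\label{eq:annealed}\\
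 \lim_{n\to\infty}\E\Psi_U(G)
 &=\lim_{\eta\downarrow0}\sup\{U(\pi(x,w))+F(q):\kappa(q)\leq\eta\}.
 \label{eq:typical}
\end{align}
The first supremum is over all systems and $B$-valued labels $w$. The
second is over plain plantings whose label is derived from $(x,w)$. For
every plain planting, each coordinate of $\boldsymbol\Psi(W^q)$ converges
in probability to a constant. If $t(q)$ is the limit, then
\begin{equation}\label{eq:envelope}
 I(t)=\sup_{O\ni t\text{ open}}\ \inf\{\kappa(q):t(q)\in O\}.
\end{equation}
\end{theorem}

\section{Proof of the principle: main ideas}\label{sec:ideas}

Suppose that a profile $t$ has probability at least $e^{-Cn}$ along some
sequence of dimensions. We must reproduce it in every large dimension at
cost $J(t)$.

\subsection{Deviations are compact perturbations}
By \eqref{eq:T2}, the conditioned matrix is at bounded Frobenius distance
from a GOE matrix. The difference is large in only boundedly many
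directions. It cannot disturb a measure on configurations whose
second-moment matrix has no large eigenvalue. The large eigenvectors of
that matrix are therefore the only ones that matter.

\subsection{Locality}
For a planted matrix and a regularized Gibbs measure, these eigenvectors
are nearly functions of the labels $y_m$ (Proposition~\ref{loc:main}). We
expand the regularized free energy in Gaussian chaos. After the revealed
fields are removed, every diagram in the expansion contains a cycle.
Integration by parts on an edge of the cycle makes its coefficient
negligible. Consequently, any matrix that contains an approximate copy of
the planted system has free energies nearly as large as the planted ones
(Proposition~\ref{cmp:main}).

\subsection{Comparing dimensions}
The relative entropy of $W^q$ from the GOE is at most the conditional
entropy of the planted label minus $nF(q)$. The labels that can be
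recovered from the matrix generate an invariant $\sigma$-algebra $\cD$,
and locality places it inside $\Omega_q$. A first moment over $\cD$ bounds
the conditional entropy by $nh(q)+o(n)$ (Proposition~\ref{ent:main}).
Conversely, each invariant $\cD$ produces about $e^{nf(y\mid\cD)}$
configurations that look like $y$. The number $h(q)$ does not involve $n$.
A count made along one sequence of dimensions thus bounds the cost of
planting in all dimensions.

\subsection{The matching bound}
We plant a stable label that records the large eigenvectors of the Gibbs
measures of the conditioned matrix. The planted profile is then close to
$t$. Its cost is at most the excess of one count over its expectation, and
so at most $J(t)$ up to a small error. Markov's inequality gives the
opposite bound. An entrywise replacement removes the Gaussian assumption.

\appendix

\section{First moments and planted matrices}\label{app:planted}

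If $v$ is $\cG$-measurable and $\E[g\cdot v]=0$, then
\begin{equation}\label{eq:shift}
 D(g+v\mid\cG)=D(g\mid\cG)+\tfrac12\E|v|^2 .
\end{equation}
This gives the equality in \eqref{eq:F}.

\begin{lemma}[Chain rule]\label{pl:chain}
Let $\cG=\cD\vee\sigma(y,TL)$.
\begin{enumerate}
\item If a $\cG$-measurable label $y'$ refines $y$, then
$F(y',L\mid\cD)=F(y,L\mid\cD)$.
\item Let $e\in Q^\perp L^2(y)$ be a unit vector orthogonal to $L$, and let
$g'$ be the component of $Te$ orthogonal to $L+\R e$. Then
\[
 F(y,L+\R e\mid\cD)=F(y,L\mid\cD)-D(g'\mid\cG)-\tfrac14\langle e,Te\rangle^2 .
\]
\end{enumerate}
If $y'$ is derived from $y$, then $F(y'\mid\cD)\leq F(y\mid\cD)$ and
$f(y'\mid\cD)=f(y\mid\cD)$.
\end{lemma}
\begin{proof}
Use the second line of \eqref{eq:F}. In (1), both $H$ and $D$ increase by
$H(y'\mid\cD,y)$. In (2), put $\alpha=\langle e,Te\rangle$ and
$\beta=(\langle u_j,Te\rangle)_j$. By \eqref{eq:shift}, $D$ increases by
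$D(Te\mid\cG)=D(g'\mid\cG)+\frac12(\alpha^2+|\beta|^2)$, while $\|M\|_F^2$
increases by $\alpha^2+2|\beta|^2$. The inequality for $F$ follows from
(1) and (2). The join of two labels derived from $y$ is derived from each
of them, which gives the equality for $f$.
\end{proof}

\begin{lemma}[First moment]\label{pl:first}
Let $z,y$ be labels, let $\phi$ be an $\R^r$-valued function on the
alphabet of $y$, and let $Z\in L^2(\Omega;\R^r)$. Suppose that
$M=\E[\phi(y)Z^{\mathsf T}]$ is symmetric and that
\[
 \tau>H(y\mid z)-D(Z\mid z,y)+\tfrac14\|M\|_F^2 .
\]
There is $\rho>0$ with the following property. For any deterministic
labelings $z^n$ and projections $P$ of bounded rank, count the
configurations $w$ such that
\begin{enumerate}
\item the Gram matrix of $P^\perp\phi(w)$ is within $\rho$ of the identity;
\item the empirical law of $(z^n,w,P^\perp GP^\perp\phi(w))$ is within
$\rho$ of the law of $(z,y,Z)$.
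\end{enumerate}
For large $n$, the expected count is at most $e^{\tau n}$.
\end{lemma}
\begin{proof}
All errors below tend to zero with $\rho$. There are at most
$e^{n(H(y\mid z)+o(1))}$ candidates $w$. Fix one, and orthonormalize
$P^\perp\phi(w)$ to obtain $\hat u$. Let $\Pi_0$ project onto
$\ran P+\operatorname{span}\hat u$. Then
$P^\perp G\hat u=\hat M\hat u+\Pi_0^\perp g$, where $g$ consists of $r$
standard Gaussian vectors and $\hat M$ is an independent symmetric matrix
with density proportional to $e^{-n\|\hat M\|_F^2/4}$.

Condition (2) forces $\hat M=M+o(1)$, an event of probability at most
$e^{-n(\|M\|_F^2/4-o(1))}$. At the cost of a factor two, impose also the
independent event $\|\Pi_0g\|\leq\rho$. Then $Z^*=M\hat u+g$ has, jointly
with $(z^n,w)$, an empirical law close to that of $(z,y,Z)$. On this event
the density of $Z^*$ with respect to the standard Gaussian law is
$e^{n(\|M\|_F^2/2+o(1))}$. By Sanov's theorem and lower semicontinuity, its
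standard Gaussian probability is at most $e^{-n(D(Z\mid z,y)-o(1))}$, with
an arbitrarily large exponent if $D$ is infinite. Multiply the bounds.
\end{proof}

Random matrices $W_n$, indexed by an infinite set of dimensions,
\emph{converge} to a system if each label $y$ has random \emph{lifts}
$y^n$ such that the joint empirical law of finitely many lifts and their
fields converges in probability, for $d$, to the corresponding law in the
system. If $\|W_n\|\leq K$ with probability tending to one, it suffices to
lift an increasing generating sequence of labels, by a diagonal argument.

Let $q$ be a planting, with $u,M,g$ as in \eqref{eq:F}. Draw $n$
independent copies of $(z,y,g)$, giving $z^n$, $y^n$ and
$g_1,\ldots,g_r\in\R^n$. On $\R^n$, let $P$ be $0$ or $P_{z^n}$ according to
the kind of planting. Orthonormalize the vectors $P^\perp u_j(z^n,y^n)$ to
obtain $\hat u_j$, let $\Pi$ project onto their span, and put
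$\Pi_0=P+\Pi$. With an independent $G$, define
\[
 W^q=\sum_{j,k}M_{jk}\,\hat u_j\otimes\hat u_k+\Pi G\Pi
 +\sum_j\bigl(\Pi_0^\perp g_j\otimes\hat u_j+\hat u_j\otimes\Pi_0^\perp g_j\bigr)
 +\Pi_0^\perp G\Pi_0^\perp .
\]
On the exponentially rare event that the vectors are dependent, set
$W^q=P^\perp GP^\perp$. In the plain case, a permutation depending only on
the sampled species makes them agree with the deterministic $x^n$ at all
but $o(n)$ sites, in probability. We identify the two labelings in free
energies.

\begin{lemma}\label{pl:matrix}
The planted matrices have the following properties.
\begin{enumerate}
\item $H(y^n\mid W^q,z^n)\geq nF(q)$. If $q$ is plain, then
\begin{equation}\label{eq:cost}
 \E\KL\bigl(\operatorname{Law}(W^q\mid z^n)\,\|\,G\bigr)
 \leq H(y^n\mid W^q,z^n)-nF(q).
\end{equation}
\item $\|W^q\|^2$ is uniformly integrable, and $\|W^q\|\leq2\|T\|+3$ with
probability tending to one.
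\item $W^q$ converges to $(\Omega_q,T_q)$, and the fields of each $y_m$ also
converge in second moment. Let stage $m\geq1$ reveal the action of $W^q$ on
functions of $y_m^n$. Given the stages up to $m$, the labeling $y_{m+1}^n$
is determined, and $W^q=Y_m+P_m^\perp GP_m^\perp$, where $Y_m$ is known and
of bounded rank and $G$ is an independent GOE matrix.
\end{enumerate}
\end{lemma}
\begin{proof}
If $M=0$ and the $g_j$ are standard Gaussian, the construction gives
$P^\perp GP^\perp$. By data processing, the expected relative entropy from
this law, given the labels, is at most
$nD(g\mid z,y)+\frac n4\|M\|_F^2=n(H(y\mid z)-F(q))$. It equals the expected
relative entropy given $z^n$ alone, plus
$nH(y\mid z)-H(y^n\mid W^q,z^n)$. This proves (1).

The law of large numbers gives (2) and shows that
$W^q\hat u=M\hat u+g+o(1)$ in norm. For (3), apply the recipe of
Section~\ref{sec:formulas} to $W^q$. Each stage reveals linear functions
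of the remaining Gaussian matrix that are chosen from the past, so the
unrevealed compression remains Gaussian. For new orthonormal vectors $e$,
the vectors $P_m^\perp Ge$ are independent standard Gaussian vectors up to
errors of norm $o(1)$, and $P_mW^qe$ is fixed by symmetry. The cells are
continuity sets, so induction gives convergence. The norm bound passes to
$T_q$, which therefore extends to $L^2(\Omega_q)$.
\end{proof}

Let $\cD$ be invariant and $F(y\mid\cD)>-\infty$. Let $z$ run through an
increasing sequence of labels generating $\cD$, each of which determines
$x$ and all $\cD$-measurable functions of $y$. Let $q_z$ be the centered
planting with operator $TQ^\perp$ and labels $z,y$.

\begin{lemma}\label{pl:fano}
If $y$ is derived from $w$ over $\cD$, then
\[
 \liminf_z\liminf_n\tfrac1nH(w^n\mid W^{q_z},z^n)\geq F(y\mid\cD).
\]
If $q$ is plain and $y$ is derived from $(x,w)$, then
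$H(w^n\mid W^q,z^n)\geq nF(q)-o(n)$.
\end{lemma}
\begin{proof}
Choose $\phi$ so that $Q^\perp\phi(y)$ is an orthonormal basis of
$Q^\perp L^2(y)$. Then $P_z^\perp\phi(y)$ is a basis of $P_z^\perp L^2(y)$
whose Gram matrix tends to the identity. Martingale convergence of $H$ and
$D$ gives $F(q_z)\to F(y\mid\cD)$.

For fine $z$, each step of the derivation is predicted with arbitrarily
small error probability by an almost everywhere continuous function of
$z$, the current label and its fields under $TQ^\perp$. The same
predictions work for $W^{q_z}$. Fano's inequality at each site makes
$n^{-1}H(y^n\mid w^n,W^{q_z},z^n)$ arbitrarily small. Now apply
Lemma~\ref{pl:matrix}(1). The plain case is identical.
\end{proof}

\begin{proof}[Proof of \eqref{eq:annealed}]
We have $|\Psi_U(G)|\leq C(1+\|G\|)$, so for the upper bound we may restrict
to $\|G\|\leq K$ with $K$ large. The empirical laws of $y=(x,w)$ and its
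fields then lie in a compact set. Each limit law comes from a system, on
extending the operator from $L^2(y)$ by symmetry. A finite cover and
Lemma~\ref{pl:first}, with $P=0$, give the upper bound. For the lower
bound, use the law of the planted pair $(W^q,w^n)$ in the Gibbs variational
principle. Its entropy minus its relative entropy is at least
$nF(q)-o(n)$, as in the proof of Lemma~\ref{pl:matrix}.
\end{proof}

\section{Locality}\label{app:locality}

Fix a potential $U$, for any species labeling, and $\lambda>0$. For a
probability measure $\nu$ on $B^n$ put
\[
 \Gamma_W(\nu)=\tfrac1nH(\nu)+\int U(\pi(W;x,w))\dd\nu,\qquad
 C(\nu)=\int\sum_b\ind_{w=b}\otimes\ind_{w=b}\dd\nu .
\]
The matrix $C(\nu)$ is positive semidefinite with trace one, and
$\max_\nu\Gamma_W(\nu)=\Psi_U(W)$. For symmetric $S$ define
\begin{equation}\label{loc:theta}
 \Theta(W,S)=\max_\nu\{\Gamma_W(\nu)+\tr(SC(\nu))-\lambda\|C(\nu)\|_F^2\}.
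\end{equation}
The maximizer is unique, and its matrix is $C(W,S)=\nabla_S\Theta$. At
$S=0$ we call it the \emph{regularized Gibbs measure} and write $C(W)$ for
its matrix. It satisfies $\Gamma_W(\nu)\geq\Psi_U(W)-\lambda$.

The function $\Theta$ is Lipschitz in the operator norm, uniformly in $n$.
If two objectives of the form \eqref{loc:theta} differ by at most $\delta$,
strong concavity in $C$ shows that their maximizers satisfy
\begin{equation}\label{loc:stable}
 \lambda\|C-C'\|_F^2\leq\delta .
\end{equation}
The Ornstein--Uhlenbeck flow moves a GOE matrix by $O(\sqrt s)$ in operator
norm in time $s$. By \eqref{loc:stable}, smoothing $C$ along this flow
changes it little in $L^2$ when $s$ is small, uniformly in $n$. In
particular, its chaos expansion has uniformly small tails.

\begin{lemma}\label{loc:cycle}
Partition the sites into a fixed number of classes of size at least $cn$.
Let $P$ project onto the vectors that are constant on classes. Let $\Theta$
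be a function of $P^\perp G_1P^\perp$ and $P^\perp G_2P^\perp$, where $G_1$ and
$G_2$ are independent GOE matrices. Suppose that $\Theta$ is $1$-Lipschitz
in the operator norm and invariant under the permutations that preserve
the classes. Then its chaos components satisfy $n\E\Theta_k^2\to0$ for
each fixed $k\geq1$, uniformly in $\Theta$.
\end{lemma}
\begin{proof}
The kernel of $\Theta_k$ is an invariant tensor with $2k$ site indices,
fixed by $P^\perp$ in each index. Invariant tensors are spanned by the
following ones: partition the $2k$ positions into blocks, and require the
indices in each block to be equal and to lie in a prescribed class.
Applying $P^\perp$ annihilates those with a singleton block. The others,
once normalized, are asymptotically orthonormal and are changed by $o(1)$
under $P^\perp$.

View the blocks as the $v$ vertices of a multigraph with $k$ edges, each
edge $e$ assigned to a matrix $G_e\in\{G_1,G_2\}$. All degrees are at least
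two. It suffices to prove $\sqrt n\,\E[\Theta\Xi]\to0$ for the Wick
polynomial
\[
 \Xi=n^{-v/2}\sum_i{:}\prod_{e=ab}\sqrt n\,(G_e)_{i(a)i(b)}{:}\,,
\]
where $i$ maps each vertex into its class.

Choose an edge $ab$ on a cycle, allowing loops and multiple edges. Define
the matrix entry $N_{jl}$ by the same sum, with this edge omitted and with
$i(a)=j$, $i(b)=l$. The gradient of $\Theta$ in either matrix has trace
norm at most one. Gaussian integration by parts therefore gives
\[
 \sqrt n\,|\E[\Theta\Xi]|\leq2\E\|N\|
 \leq2\bigl(\E\tr(NN^{\mathsf T})^2\bigr)^{1/4}.
\]

Expand the last expectation over four copies of the graph. The trace
identifies $b_1=b_2$, $a_2=a_3$, $b_3=b_4$ and $a_4=a_1$. Wick's formula
pairs each remaining edge with an edge of another copy and identifies
their endpoints. Every vertex is thus identified with a vertex of another
copy. A term with $s$ identification classes is at most $n^{s-2v}$, and
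$s\leq2v$.

If $s=2v$, each vertex has exactly one partner, so $a\neq b$. Adjacent
vertices of the first copy have their partners in the same copy. The rest
of the cycle joins $a_1$ to $b_1$, but their partners lie in copies $4$
and $2$. This is impossible. Hence $\E\tr(NN^{\mathsf T})^2=O(1/n)$.
\end{proof}

\begin{proposition}[Locality]\label{loc:main}
Let $q$ be a planting, and let the species labeling in \eqref{loc:theta} be
a fixed function of some $y_l^n$. Then
\[
 \lim_{m\to\infty}\limsup_{n\to\infty}\E\|P_m^\perp C(W^q)P_m^\perp\|_F^2=0 .
\]
\end{proposition}
\begin{proof}
Fix $\eta>0$. Let $\mathcal S_m$ be the space of symmetric matrices
supported on $\ran P_m^\perp$. Given the first $l$ stages, $C=C(W^q)$ is a
function of a Gaussian element of $\mathcal S_l$. Let $\tilde C$ be its
Ornstein--Uhlenbeck smoothing at a time $s$, independent of $n$, with
$\E\|C-\tilde C\|_F^2\leq\eta$. The chaos expansion gives
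$\frac2n\E\|\nabla\tilde C\|_F^2\leq1/s$.

Let $\E_m$ average over the block $\mathcal S_m\ominus\mathcal S_{m+1}$,
keeping the first $m$ stages and the component in $\mathcal S_{m+1}$ fixed.
For each sample these blocks are orthogonal. The conditional Gaussian
Poincar\'e inequality gives
\[
 \sum_{m\geq l}\E\|\tilde C-\E_m\tilde C\|_F^2\leq1/s .
\]
For any $m_0\geq l$, some $m\in[m_0,m_0+1/(s\eta)]$ therefore satisfies
$\E\|C-\E_mC\|_F^2\leq4\eta$.

Condition on the first $m$ stages. Let $G_0$ be the GOE component in the
block, and let $G_1,G_2$ be independent GOE components in
$\mathcal S_{m+1}$. For $\gamma>0$ put
\[
 \bar\Theta(G_1,G_2)=\E_{G_0}\Theta(P_{m+1}Y_mP_{m+1}+G_0+G_1,\ \gamma G_2),
\]
and define $\bar C$ by the same average of $C(\cdot,\cdot)$.
Lemma~\ref{loc:cycle} applies to a multiple of $\bar\Theta$, with the
partition $y_{m+1}^n$. Thus each fixed chaos component of
$\nabla_{G_2}\bar\Theta=\gamma P_{m+1}^\perp\bar CP_{m+1}^\perp$ tends to
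zero. The chaos tails are uniformly small, so
$P_{m+1}^\perp\bar CP_{m+1}^\perp\to0$ in $L^2$.

By \eqref{eq:mesh}, $\|Y_m-P_{m+1}Y_mP_{m+1}\|\leq2^{1-m}+o(1)$ in
probability. For large $m_0$ and small $\gamma$, \eqref{loc:stable} gives
$\limsup_n\E\|\bar C-\E_mC\|_F^2\leq\eta$. Only finitely many $m$ are
involved, and the quantity in the statement decreases with $m$. Its limit
is therefore at most $9\eta$.
\end{proof}

\begin{lemma}[Compact perturbations]\label{loc:compact}
Let $\nu_n$ be random measures on $B^n$. Let $(\theta_i,v_i)$ be the
eigenpairs of $C(\nu_n)$ in decreasing order, and suppose that
$\E\theta_i\to\bar\theta_i$ for every $i$. Let $\Delta$ be random symmetric
matrices such that $\E\|\Delta\|_F^2$ is bounded, $\|\Delta\|^2$ is uniformly
integrable, and $\|\Delta\|\leq K$ with probability tending to one. For any
random projections $P$ and any $i_0$,
\[
 \limsup_n\E\int\sum_b\|\Delta P^\perp\ind_{w=b}\|^2\dd\nu_n
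 \leq K^2\Bigl(\limsup_n\E\sum_{i\leq i_0}\theta_i\|P^\perp v_i\|^2
 +\sum_{i>i_0}\bar\theta_i\Bigr).
\]
Moreover, $\theta_i\|P^\perp v_i\|^2\leq\|P^\perp C(\nu_n)P^\perp\|_F$, and
$\theta_iv_i$ has entries in $[-1,1]$.
\end{lemma}
\begin{proof}
The integral equals $\sum_i\theta_i\|\Delta P^\perp v_i\|^2$. Since
$\theta_i\leq1/i$, the terms with $i>i_1$ sum to at most
$\|\Delta\|_F^2/i_1$. Bound the others by the operator norm, and let
$i_1\to\infty$ after $n$. The last two assertions follow from
$C\succeq\theta_iv_i\otimes v_i$ and $\theta_iv_i=Cv_i$.
\end{proof}

\section{Comparison with planted matrices}\label{app:compare}

\begin{lemma}[Embedding]\label{cmp:embed}
Let $y$ be $\eps$-stable over a base $\cD$. If the base is plain, let $q$ be
the plain planting of $y$. Otherwise let $q=q_z$ with $z$ sufficiently
fine. For every $m$ there is a measure-preserving embedding $\iota$ of
$\cF_m$ into $\Omega$ such that
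\[
 \|T\iota v-\iota T_qv\|\leq6\sqrt\eps\,\|v\|\qquad(v\in E_m\ominus\ran P).
\]
It fixes $z$, and in the plain case it also fixes $y$.
\end{lemma}
\begin{proof}
\emph{The initial variables.} In the plain case, let $\iota$ be the identity
on $\cF_0$. In the invariant case, let $u=(u_1,\ldots,u_r)$ be an
orthonormal basis of $Q^\perp L^2(y)$. We may assume $r\geq1$, since
otherwise $\cF_m=\sigma(z)$. Let $V$ be the vector of fields of $y$ under
$TQ^\perp$. As $z$ increases, the conditional law of $(y,V)$ given $z$
approaches its conditional law given $\cD$ in mean squared quadratic
Wasserstein distance.

Finiteness of $F$ implies that $Tu$ has a conditional density given
$(\cD,y)$. Its successive conditional distribution functions give a uniform
point of $[0,1]^r$ independent of $(\cD,y)$. Approximate $V$ in $L^2$ by a
function of $\cD$, $y$ and finitely many binary digits of this point. Use
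the remaining digits to realize a conditional optimal coupling. We obtain a
pair $(\iota y,\iota V)$, measurable in $(\cD,y,V)$, whose conditional law
given $\cD$ is that of $(y,V)$ given $z$. It is arbitrarily close to
$(y,V)$ for fine $z$.

In both cases there is an orthonormal basis $e_1,\ldots,e_r$ of
$E_0\ominus\ran P$ with
\[
 \sum_{j\leq r}\bigl(\|u_j-\iota e_j\|^2+\|Tu_j-\iota T_qe_j\|^2\bigr)
 \leq\gamma^2,
\]
where $\gamma$ is as small as we wish. Constants below depend only on $r$
and $\|T\|$.

\emph{The later fields.} List the later basis vectors as
$e_{r+1},e_{r+2},\ldots$, with Gaussians $g_k$. Put $Re_j=u_j$ for $j\leq r$
and $L_k=\operatorname{span}(Re_1,\ldots,Re_k)$. Suppose that the Gaussians
before $g_k$ have been embedded, so that $\iota e_k$ is defined. The
embedded variables are conditionally independent of $\cD$ given $z$. Hence
$Q\iota e_k=0$. Let $Re_k$ be the normalized component of $\iota e_k$
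orthogonal to $L_{k-1}$.

Refine the current label so that it determines $\iota e_k$, and add $Re_k$
to $L_{k-1}$. These are the two steps of Lemma~\ref{pl:chain}. Denote the
variables in its second part by $g_k'$, $\cG_k$ and
$\alpha_k=\langle Re_k,TRe_k\rangle$. Define $\iota g_k$ as the conditional
monotone transport of $g_k'$ to a standard Gaussian, given $\cG_k$. It is
independent of $\cG_k$, which continues the induction. All labels used are
derived from $y$. Stability and Talagrand's inequality give
\begin{equation}\label{cmp:cost}
 \sum_{k>r}\|\alpha_kRe_k+g_k'-\iota g_k\|^2
 \leq8\sum_{k>r}\bigl(D(g_k'\mid\cG_k)+\tfrac14\alpha_k^2\bigr)\leq8\eps .
\end{equation}

\emph{The operator bound.} For $k>r$, the vector $\iota e_k$ is orthogonal
to its predecessors $\iota e_j$, and
$\langle\iota e_k,u_j\rangle=\langle\iota e_k,u_j-\iota e_j\rangle$ for
$j\leq r$. By Bessel's inequality, the squared norms of its projections
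onto $L_{k-1}$ sum over $k$ to at most $2\gamma^2$. Thus $R$ is a
well-defined isometry, and $\|R-\iota\|_F\leq C\gamma$.

Let $Ne_k$ be the component of $T_qe_k$ orthogonal to $e_1,\ldots,e_{k-1}$,
so that $Ne_k=g_k$ for $k>r$ and $\|N\|\leq C$. Let $N'e_k$ be the component
of $TRe_k$ orthogonal to $L_{k-1}$. By \eqref{cmp:cost},
$\|N'-\iota N\|_F\leq\sqrt{8\eps}+C\gamma$. Symmetry gives
\[
 T_qe_k=Ne_k+\sum_{j<k}\langle Ne_j,e_k\rangle e_j,\qquad
 TRe_k=N'e_k+\sum_{j<k}\langle N'e_j,Re_k\rangle Re_j .
\]
The two triangular coefficient matrices differ in Frobenius norm by at most
$\|N'-\iota N\|_F+\|N\|\,\|R-\iota\|_F$. The first is $T_q-N$ and has
bounded operator norm. Hence
$\|T\iota-\iota T_q\|\leq2\sqrt{8\eps}+C\gamma\leq6\sqrt\eps$, uniformly in
$m$.
\end{proof}

Call a sequence $W_n$ \emph{tame} if $\KL(W_n\|G)=O(n)$, the variables
$\|W_n\|^2$ are uniformly integrable, and $\|W_n\|\leq K$ with probability
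tending to one. Plain planted matrices are tame.

\begin{lemma}[Coupling]\label{cmp:couple}
Let $W_n$ be tame and converge to $(\Omega,T)$, and let $q$ be as in
Lemma~\ref{cmp:embed}. For every $m\geq1$, one can couple $W_n$ with a copy
$\hat W$ of $W^q$ whose sites have been permuted, so that
$\Delta=W_n-\hat W$ satisfies the hypotheses of Lemma~\ref{loc:compact}
with norm bound $3K+3$, and
\begin{equation}\label{cmp:small}
 \sup_{\|v\|\leq1}\|\Delta(P_m-P)v\|_1\leq6\sqrt\eps+2^{1-m}+o(1)
\end{equation}
in probability. The labels fixed by $\iota$ agree in the two matrices
outside $o(n)$ sites.
\end{lemma}
\begin{proof}
Let $\tilde y$ lift $\iota y_{m+1}$. Its entropy is $O(n)$. Applying
\eqref{eq:T2} conditionally on $\tilde y$ gives a GOE matrix $G$,
independent of $\tilde y$, with $\E\|W_n-G\|_F^2=O(1)$. Independently run
the first $m$ stages of the planted model. Permute its sites so that
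$y_{m+1}^n$ agrees with $\tilde y$ outside $o(n)$ sites, and set
$\hat W=Y_m+P_m^\perp GP_m^\perp$. By Lemma~\ref{pl:matrix}, this is a
permuted planted matrix, and the bounds on $\|\Delta\|$ and
$\|\Delta\|_F$ hold.

Let $v$ be a unit vector of the finite-dimensional space
$E_m\ominus\ran P$. By \eqref{eq:mesh}, $\hat Wv$ is within $2^{-m}+o(1)$ of
the function $P_{m+1}T_qv$ evaluated at $\tilde y$. By
Lemma~\ref{cmp:embed}, $W_nv$ is within $6\sqrt\eps+2^{-m}+o(1)$ of the same
vector in $\|\cdot\|_1$.
\end{proof}

\begin{proposition}\label{cmp:main}
Let $W_n$ be tame and converge to $(\Omega,T)$, and let $U$ be a potential.
\begin{enumerate}
\item If $q$ is the plain planting of an $\eps$-stable label, then
$\limsup_n\E[\Psi_U(W^q)-\Psi_U(W_n)]\leq C_U\sqrt\eps$.
\item For every invariant $\cD$ and every $B$-valued label $w$,
\[
 \liminf_n\E\Psi_U(W_n)\geq U(\pi(x,w))+f(w\mid\cD).
\]
\end{enumerate}
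\end{proposition}
\begin{proof}
We may pass to subsequences freely. In Lemma~\ref{cmp:couple}, let $\nu$ be
a regularized Gibbs measure of $\hat W$, for any potential. The law of the
eigenvalues of $C(\nu)$ does not depend on $m$, and we may assume that
their means converge. In Lemma~\ref{loc:compact}, choose $i_0$ large and
then choose $m$ by Proposition~\ref{loc:main}. Together with
\eqref{cmp:small}, this gives
\begin{equation}\label{cmp:robust}
 \limsup_n\E\int\|\Delta P^\perp\ind_{w'=b}\|_1\,\nu(\mathrm dw')
 \leq7\sqrt\eps .
\end{equation}
For (1), $P=0$, and \eqref{cmp:small} also controls the fields of $x$. Use
$\nu$ as a trial measure for $W_n$ and let $\lambda\downarrow0$.

For (2), assume that $f=f(w\mid\cD)$ is finite. Choose an $\eps$-stable $y$
derived from $w$. Take $q=q_z$ with $z$ so fine that Lemma~\ref{cmp:embed}
applies, that Lemma~\ref{pl:fano} gives conditional entropy at least
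$n(f-\eps)$, and that the $\cD$-measurable variables $Q\ind_{w=b}$,
$TQ\ind_{w=b}$ and $T\ind_{x=a}$ are within $\eps$ of $L^2(z)$.

Treat $z$ as the species. Let $p$ be the type of $(z,w)$ under $TQ^\perp$,
and define $\nu$ with the potential $-\Lambda d(\cdot,p)$ and
$\lambda=\eps$. The conditional law of $w^n$ given $(W^q,z^n)$ is a trial
measure of expected value at least $f-\eps-o(1)$. Hence
$\E H(\nu)\geq n(f-2\eps-o(1))$, and under $\nu$ the mean distance from
$\pi(\hat W;z^n,w')$ to $p$ is $O(1/\Lambda)$. Since $\hat WP=0$,
\[
 W_n\ind_{w'=b}=\hat W\ind_{w'=b}+W_nP\ind_{w'=b}+\Delta P^\perp\ind_{w'=b}.
\]
For large $\Lambda$, the middle term is on average within $O(\eps)$, in
$\|\cdot\|_1$, of the function $P_zTQ\ind_{w=b}$ of $z^n$. The last term is
controlled by \eqref{cmp:robust}. The mean distance from $\pi(W_n;x,w')$ to
$\pi(x,w)$ is therefore $O(\sqrt\eps)$, with a constant depending only on
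$K$, $|A|$ and $|B|$. Use $\nu$ as a trial measure and let
$\eps\downarrow0$.
\end{proof}

\section{The cost of planting}\label{app:entropy}

\begin{proposition}\label{ent:main}
For every plain planting,
$\limsup_nn^{-1}H(y^n\mid W^q,z^n)\leq h(q)$. Consequently, the relative
entropy in \eqref{eq:cost} is at most $n\kappa(q)+o(n)$.
\end{proposition}
\begin{proof}
Write $W=W^q$ and $h=h(q)$. If the bound fails, there is $\delta>0$ such
that, along a subsequence and with probability at least $\delta$,
\begin{equation}\label{ent:bad}
 \Prob(y^n\mid W,z^n)\leq e^{-n(h+\delta)} .
\end{equation}

\emph{Labelings determined by the matrix.} Enumerate the pairs
$(U,\lambda)=(-k\,d(\cdot,p),1/k)$, where $k\geq1$ and $p$ runs through a
countable dense set of laws, for all alphabets. Fix a measurable choice of
eigenvectors. Let $\mathcal Z_1=\{z^n\}$. A member of $\mathcal Z_{k+1}$
refines some $\zeta\in\mathcal Z_k$ by the indicator $\ind\{v>s\}$, where $s$
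is real. Here $v$ is either a field of a function $\zeta'$ of $\zeta$, or one
of the first $k$ eigenvectors of $C(W)$, computed with species $\zeta'$ and
one of the first $k$ pairs. For fixed $k$, the list $\mathcal Z_k$ is
determined by $(W,z^n)$ and has size polynomial in $n$.

\emph{Choice of samples.} Along the subsequence we choose deterministic
samples that satisfy \eqref{ent:bad} and the following conditions.
\begin{enumerate}
\item $\|W\|\leq K$, and $W$ converges to $(\Omega_q,T_q)$.
\item $\lim_m\limsup_n\|P_m^\perp C(W)P_m^\perp\|_F=0$ for each listed pair and
each species labeling that is a function of some $y_l$.
\item Fix $k$ and a ball $O$ from a countable base. For large $n$ and all
$\zeta\in\mathcal Z_k$, if some refinement $w$ of $y^n$ has
$\pi(W;\zeta,w)\in O$, then at least $e^{n(h+\delta)-\sqrt n}$ configurations
have type in $O$.
\item For each labeling $\zeta$ with at most $k$ values there is a matrix
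$G_\zeta$ with $\|G_\zeta\|\leq3$ and $\|W-G_\zeta\|_F\leq C_k$. For each $O$
and large $n$, the number of $w$ with
$\pi(P_\zeta^\perp G_\zeta P_\zeta^\perp;\zeta,w)\in O$ is at most $n$ times its
GOE expectation.
\end{enumerate}
These are countably many requirements. It suffices to give them limiting
failure probabilities of sum less than $\delta$ and to diagonalize.
Conditions (1) and (2) follow from Lemma~\ref{pl:matrix} and
Proposition~\ref{loc:main}.

For (3), let $\Sigma$ be the set of labelings that have a refinement with
type in $O$. It is determined by $(W,z^n)$ and $\zeta$. The chance that
$y^n$ lies in $\Sigma$ and has conditional probability below
$e^{-\sqrt n}/|\Sigma|$ is at most $e^{-\sqrt n}$. Sum over $\mathcal Z_k$.

For (4), the acceptable matrices $G_\zeta$ have GOE probability at least
$1/2$. By Gaussian isoperimetry and a union bound over $\zeta$, failure has
GOE probability at most $e^{-bn}$, where $b\to\infty$ as $C_k\to\infty$.
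Since $\KL(W\|G)=O(n)$, its planted probability is $O(1/b)$.

\emph{An invariant $\sigma$-algebra.} Suppose that $\zeta^n\in\mathcal Z_k$
lifts a label of $\Omega_q$. It can be approximated in Hamming distance by
functions of the $y_l^n$, so (2) extends to it by \eqref{loc:stable}. Let $v$
be an eigenvector whose eigenvalue has a positive limit. By (2) and
Lemma~\ref{loc:compact}, $v$ is approximated in norm by functions of the
$y_m^n$. Along a subsequence it therefore represents an element of
$L^2(\Omega_q)$. Fields also represent such elements. Thresholding at a
level that is not an atom gives another lift.

We iterate and diagonalize, thresholding each such vector at a dense set of
levels. This gives increasing labels $\zeta_k$ with lifts in
$\mathcal Z_k$, which generate an invariant $\sigma$-algebra $\cD$. Write
$Q_k=P_{\zeta_k}$. For every $k$ and every listed pair, each eigenvector $v$
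of $C(W)$ with species $\zeta_k$ and positive limiting eigenvalue satisfies
\begin{equation}\label{ent:closed}
 \lim_{k'\to\infty}\limsup_n\|Q_{k'}^\perp v\|=0 .
\end{equation}

\emph{The first moment over $\cD$.} Choose $\bar y$ derived from $y$ over
$\cD$ with $F(\bar y\mid\cD)<h+\delta/4$. Choose $\phi$ so that
$Q^\perp\phi(\bar y)$ is an orthonormal basis of $Q^\perp L^2(\bar y)$, and put
$Z=T_qQ^\perp\phi(\bar y)$. For large $j$, Lemma~\ref{pl:first} applies to
$(\zeta_j,\bar y,Z)$ with $\tau=h+\delta/4$. Fix $j$ and the resulting
$\rho$. Next fix $l\geq j$ so large that $\gamma=\|(Q-Q_l)\phi(\bar y)\|$ is
sufficiently small in terms of $\rho$, $K$ and $r$. Put
\[
 G^\circ=Q_l^\perp G_{\zeta_l}Q_l^\perp,\qquad\Delta=W-G^\circ .
\]
Then $\|\Delta\|\leq K+3$ and $\|\Delta\|_F$ is bounded. Along a subsequence,
the limits $\lim_n\|\Delta Q_k\|_F^2$ exist. They are increasing and bounded
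in $k$, so
\begin{equation}\label{ent:tail}
 \lim_{k\to\infty}\sup_{k'\geq k}\lim_n\|\Delta(Q_{k'}-Q_k)\|_F=0 .
\end{equation}

For $k\geq l$, choose a listed $p$ within $k^{-2}/2$ of the type of
$(\zeta_k,\bar y)$. Let $\nu_k$ be the regularized Gibbs measure with species
$\zeta_k$ for the pair $(-k\,d(\cdot,p),1/k)$. By (3), its entropy is at least
$n(h+\delta-2/k-o(1))$, and its mean distance from $p$ is $O(1/k)$. The
eigenvector expansion in the proof of Lemma~\ref{loc:compact}, together
with \eqref{ent:closed} and \eqref{ent:tail}, gives
\[
 \lim_{k\to\infty}\limsup_n\int\|\Delta Q_k^\perp\phi(w)\|^2\dd\nu_k=0 .
\]
Now write
\[
 G^\circ\phi(w)=WQ_l^\perp\phi(w)-\Delta(Q_k-Q_l)\phi(w)-\Delta Q_k^\perp\phi(w).
\]
Let $n\to\infty$ and then $k\to\infty$. With $\nu_k$-probability tending to
one, $Q_k\phi(w)$ is close to $Q_k\phi(\bar y^n)$. The variable
$T_qQ_l\phi(\bar y)$ is $\cD$-measurable, so it is approximated by a function
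of a fixed $\zeta_{k_0}$. It follows that the joint law of $\zeta_j$, $w$ and
the first term approaches that of
$(\zeta_j,\bar y,T_qQ_l^\perp\phi(\bar y))$. This law is within $O(K\gamma)$ of
the law of $(\zeta_j,\bar y,Z)$. The second term has norm at most
$(K+3)\gamma+o(1)$, and the third vanishes. The Gram matrix of
$Q_l^\perp\phi(w)$ is within $\gamma^2+o(1)$ of the identity.

For large $k$ and $n$, a set of $\nu_k$-probability close to one thus
satisfies both conditions of Lemma~\ref{pl:first} for $G^\circ$, with
tolerance $\rho/2$. The entropy bound gives this set at least
$e^{n(h+\delta/2)}$ elements. Their types lie in a compact set. Cover it by
finitely many basic balls on which both conditions hold with tolerance
$\rho$. By (4) and Lemma~\ref{pl:first}, the set has
$O(ne^{n(h+\delta/4)})$ elements. This is a contradiction.
\end{proof}

\section{Proofs of the main results}\label{app:main}

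\subsection{Transfer between dimensions}
Let $\mathcal E_n\subseteq\{\|G\|\leq K\}$ be events of probability at least
$e^{-n(\tau+o(1))}$ along a subsequence. They may involve auxiliary
randomness. Suppose that we are also given countably many random vectors
with entries in $[-1,1]$.

Starting from $x^n$, define increasing labelings by recording finer and
finer roundings of these vectors and of the truncated fields of earlier
labelings. The joint empirical laws of all these labelings and fields lie
in a compact metrizable space. Cover it by finitely many small sets, retain
the most likely one, and diagonalize. After passing to a subsequence and
shrinking $\mathcal E_n$ without changing $\tau$, the conditioned matrices
$W_n$ converge to a system. They are tame, and all the roundings are lifts.
We call this an \emph{extracted sequence}. By Lemma~\ref{pl:first} and
Markov's inequality, every label satisfies $F(y)\geq-\tau$.

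\begin{lemma}[Transfer]\label{fin:transfer}
Let $W_n$ be an extracted sequence, $y_0$ a label, and $\eta>0$. There is a
potential $V$ such that, for every sufficiently small $\eps$, some
$\eps$-stable label derived from $y_0$ has a plain planting $q$ with
\[
 \kappa(q)\leq\liminf_n\E\Psi_V(W_n)-\bar\Psi_V+\eta .
\]
\end{lemma}
\begin{proof}
Choose $w$ derived from $y_0$ with $F(w)\leq f(y_0)+\eta/3$. Put
$V=-\Lambda d(\cdot,\pi(x,w))$. For large $\Lambda$, Lemma~\ref{pl:first}
gives $\bar\Psi_V\leq F(w)+\eta/3$. Choose an $\eps$-stable $y$ derived from
$w$. Then $F(q)\geq f(y_0)\geq\bar\Psi_V-2\eta/3$.

In $\Omega_q$, the label $y$ is derived from $w$ over every invariant $\cD$,
so $f(y\mid\cD)=f(w\mid\cD)$. Apply Proposition~\ref{cmp:main}(2) to the tame
sequence $W^q$, and then Proposition~\ref{cmp:main}(1) to $W_n$. This gives
\[
 h(q)\leq\liminf_n\E\Psi_V(W^q)\leq\liminf_n\E\Psi_V(W_n)+C_V\sqrt\eps .
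\]
Subtract the bound for $F(q)$.
\end{proof}

\subsection{Typical and planted profiles}
\begin{proof}[Proof of \eqref{eq:typical}]
Let the label of $q$ be derived from $(x,w)$. Use the conditional law of
$w^n$ as a trial measure. Lemma~\ref{pl:fano} gives
$\liminf_n\E\Psi_U(W^q)\geq U(\pi(x,w))+F(q)$. By
Proposition~\ref{ent:main} and \eqref{eq:T2},
\begin{equation}\label{fin:lower}
 \liminf_n\E\Psi_U(G)\geq U(\pi(x,w))+F(q)-C_U\sqrt{\kappa(q)} .
\end{equation}

Conversely, take a subsequence on which $\E\Psi_U(G)$ tends to its upper
limit $\psi$. Sample $w^n$ from the Gibbs measure, and extract a sequence
with $\tau=0$ in which $w^n$ lifts a label $w$. Let $y$ refine $(x,w)$, and
fix $\delta>0$. Let $\Sigma$ consist of the configurations $w'$ for which
$(x^n,w')$ has a refinement with type sufficiently close to that of $y$.
Each of the following events has exponentially small unconditional
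probability:
\begin{itemize}
\item $\Psi_U(G)<\psi-\delta$, by Gaussian concentration;
\item $|\Sigma|>e^{n(F(y)+\delta)}$, by Lemma~\ref{pl:first};
\item $w^n\in\Sigma$, while $\Sigma$ has Gibbs mass below $e^{-\delta n}$.
\end{itemize}
Since $w^n\in\Sigma$ with probability $e^{-o(n)}$, we obtain
$\psi\leq U(\pi(x,w))+F(y)$. Markov's inequality gives
$\limsup_n\E\Psi_V(W_n)\leq\bar\Psi_V$ for every $V$. Hence
Lemma~\ref{fin:transfer}, with $y_0=(x,w)$, supplies such a $y$ with
$\kappa(q)\leq\eta$. Together with \eqref{fin:lower}, this proves
\eqref{eq:typical}.
\end{proof}

We next show that planted profiles converge. Up to an operator norm error
$2^{1-m}+o(1)$, the matrix $W^q$ equals
$P_{m+1}Y_mP_{m+1}+P_m^\perp GP_m^\perp$. The first term acts on functions of
$y_{m+1}^n$ by a convergent matrix. On $\{\|G\|\leq3\}$, the type of $w$ for
this sum is, up to $o(1)$, a fixed continuous function of
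$\pi(G;y_{m+1}^n,w)$. Its free energy is therefore approximated by free
energies of $G$ with species $y_{m+1}^n$. These converge in probability, by
\eqref{eq:typical} and concentration. Letting $m\to\infty$ defines $t(q)$.

For probability measures $\Prob$ and $\Prob'$, the entropy inequality gives
\[
 \log\Prob(E)\geq-\frac{\KL(\Prob'\|\Prob)+\log2}{\Prob'(E)} .
\]
Apply it to the planted law, with sites permuted to match $x^n$. By
Proposition~\ref{ent:main}, every open set $O\ni t(q)$ satisfies
\begin{equation}\label{fin:planted}
 \liminf_n\tfrac1n\log\Prob\{\boldsymbol\Psi(G)\in O\}\geq-\kappa(q).
\end{equation}

\subsection{The Gaussian principle}
Let $\mathcal K_K$ be the closure of the set of profiles of matrices of norm
at most $K$. Their types lie in compact sets, on which countably many
potentials approximate all the others uniformly. Thus $\mathcal K_K$ is
compact and metrizable. The operator norm bound gives exponential
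tightness. Define
\[
 I(t)=-\inf_{O\ni t}\limsup_n\tfrac1n\log\Prob\{\boldsymbol\Psi(G)\in O\}.
\]
Markov's inequality gives $I\geq J$. We prove the following claim.
\begin{equation}\label{fin:claim}
 \begin{gathered}
 \text{If $I(t)<\infty$, $O\ni t$ is open and $\eta>0$, then some plain planting}\\
 \text{satisfies $t(q)\in O$ and $\kappa(q)\leq J(t)+\eta$.}
 \end{gathered}
\end{equation}

We may assume that $O$ restricts finitely many coordinates
$U_1,\ldots,U_k$. For large $K$, we have $t\in\mathcal K_K$. Along a
subsequence there are then events in $\{\|G\|\leq K\}$, of probability at
least $e^{-n(I(t)+o(1))}$, on which the profile tends to $t$. Let $\nu_j$ be
the Gibbs measure for $U_j$, and let $(\theta_{ji},v_{ji})$ be the
eigenpairs of $C(\nu_j)$. Extract a sequence $W_n$ using all the bounded
vectors $\theta_{ji}v_{ji}$, and arrange that
$\E\theta_{ji}\to\bar\theta_{ji}$.

Fix $\gamma>0$. Choose $i_0$ with $\sum_{i>i_0}\bar\theta_{ji}\leq\gamma$ for
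all $j$. Since $\theta\|P^\perp v\|^2\leq\|P^\perp(\theta v)\|$ for unit $v$,
a sufficiently fine rounding gives a label $y_0$ with
\[
 \sum_{i\leq i_0}\theta_{ji}\|P_{y_0^n}^\perp v_{ji}\|^2\leq\gamma
 \qquad(1\leq j\leq k).
\]
Lemma~\ref{fin:transfer} gives $q$ with
$\kappa(q)\leq t_V-\bar\Psi_V+\eta\leq J(t)+\eta$. By
Proposition~\ref{cmp:main}(1), $t_{U_j}(q)\leq t_{U_j}+C\sqrt\eps$.

For the reverse inequality, use $\nu_j$ as a trial measure for the matrix
$\hat W$ of Lemma~\ref{cmp:couple}. The planted labeling $y_m^n$ refines
$y_0^n$ outside $o(n)$ sites. Lemma~\ref{loc:compact} and
\eqref{cmp:small} give
\[
 t_{U_j}(q)\geq t_{U_j}-C\bigl(\sqrt\eps+2^{-m}+(K+1)\sqrt\gamma\bigr).
\]
The constant depends only on $U_1,\ldots,U_k$. Taking $\gamma$ and $\eps$
small and $m$ large proves \eqref{fin:claim}.

By \eqref{fin:planted} and \eqref{fin:claim}, the value of $I(t)$ is
unchanged when $\limsup$ is replaced by $\liminf$, and it equals $J(t)$
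when finite. With exponential tightness, this gives the large deviation
principle for $G$ \cite[Theorem~4.1.11 and Lemma~1.2.18]{DZ}. The same two
statements give \eqref{eq:envelope}, which completes the proof of
Theorem~\ref{main:formulas}. Gaussian concentration and
\eqref{eq:typical} show that $I$ has a unique zero.

\subsection{General entries}
Call a potential \emph{smooth} if it is a smooth function of finitely many
integrals of smooth compactly supported test functions. Such potentials
are uniformly dense on compact sets of types. Let $\Phi$ be a smooth
function, with bounded derivatives, of finitely many smooth free energies.

As a function of one entry $X_{ij}$, each $nU$ has $k$th derivative
$O(n^{-k/2})$ for $1\leq k\leq3$, uniformly in $w$ and in the other entries.
The same bounds follow for $n\Psi_U$ and $n\Phi$. Hence
$\varphi=e^{n\Phi}$ satisfies
\[
 |\varphi^{(k)}(X_{ij})|\leq Cn^{-k/2}e^{C|X_{ij}|/\sqrt n}\varphi(0).
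\]
By Taylor's formula, replacing an off-diagonal entry by a standard Gaussian
multiplies $\E e^{n\Phi}$ by $1+O(n^{-3/2})$. Replacing a diagonal entry
multiplies it by $1+O(n^{-1/2})$. The total factor is $e^{O(\sqrt n)}$.

Any bounded continuous function of the profile can be approximated on
$\mathcal K_K$ by such a $\Phi$, with a comparable bound. By exponential
tightness, $W$ and $G$ have the same limits of $n^{-1}\log\E e^{n\Phi}$ for
all bounded continuous $\Phi$. Bryc's theorem \cite[Theorem~4.4.2]{DZ}
completes the proof of Theorem~\ref{main:ldp}.

\subsection{The corollaries}
\begin{proof}[Proof of Corollary~\ref{main:single}]
On $\{\|W\|\leq K\}$, a continuous $U$ is a uniform limit of potentials.
Also,
\[
 0\leq\beta^{-1}\Psi_{\beta U}(W)-\max_wU(\pi(W;x,w))\leq\beta^{-1}\log|B| .
\]
Both quantities in the corollary thus have exponentially good
approximations by continuous functions of the profile, and these functions
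converge uniformly on the level sets of $I$. Apply
\cite[Theorem~4.2.23]{DZ}. Under linear growth,
$|\Psi_U(W)|\leq C(1+\|W\|)$, so Varadhan's lemma applies for every real
$s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:centered}]
Otherwise the event has probability at least $e^{-Cn}$ along a subsequence.
Intersect it with $\{\|G\|\leq K\}$ for large $K$ and condition on it, to
obtain a tame sequence $W_n$. Couple $W_n$ with a GOE matrix $G$ by
\eqref{eq:T2}. The centered planting with $T=0$ and $y=z=x$ has
$W^q=P_x^\perp GP_x^\perp$ and $P_m=P_x$ for all $m$. Apply
Proposition~\ref{loc:main} and Lemma~\ref{loc:compact} to its regularized
Gibbs measure, with $\Delta=P_x^\perp(W_n-G)P_x^\perp$. Along a further
subsequence, this trial measure gives
\[
 \E\Psi_U(P_x^\perp W_nP_x^\perp)
 \geq\E\Psi_U(P_x^\perp GP_x^\perp)-\lambda-o(1).
\]
For $\lambda<\delta$ this is a contradiction.
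\end{proof}

\end{document}
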